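\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cross}{\textsc{Cross}}
\newcommand{\Probe}{\textsc{Probe}}

\begin{document}

\title{Short Paths Avoiding Unknown Rectangular Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a shortest path problem in which obstacles are discovered only by
running into them. A traveller must reach a line or a point at distance $n$
in a plane containing unknown, disjoint, axis-parallel rectangles with sides
at least $1$. The best competitive ratio of a deterministic traveller is
$\Theta(\sqrt n)$, and the best randomized bound we know of,
$O(n^{4/9}\log n)$, dates from 1996. We give a randomized algorithm with
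ratio $2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$. For reaching a hyperplane
among boxes in any fixed dimension $d\ge2$, we show that the optimal
randomized ratio is $n^{1-1/(d-1)+o(1)}$. The main idea is to try routes at
random and to keep those that often carry the traveller farther than its
last several tries combined.
\end{abstract}

\section{Introduction}

Finding a shortest path becomes a different problem when the obstacles are
not part of the input. Ahmed and Lubiw~\cite{AL} considered a network with
hidden forbidden subpaths, each of which comes to light only when an attempt
to use it fails. In their model every attempt starts again from the source.
They point out that a single vehicle would instead continue from the place
where it was stopped, and they leave that model aside. It is the subject of
this paper. The vehicle, which we call the \emph{traveller}, pays for the
whole distance it covers, and we compare this with the length of a shortest
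path.

In an arbitrary graph the ratio between the two can grow linearly with the
number of obstacles, even with randomization~\cite{Westphal}. The classical
setting in which one can do better is that of Papadimitriou and
Yannakakis~\cite{PY} and Blum, Raghavan and Schieber~\cite{BRS}. The
obstacles are disjoint axis-parallel rectangles, and the target is at
distance $n$. It is either a point or an axis-parallel line, and the second
case is called the \emph{wall problem}. The optimal deterministic ratio is
$\Theta(\sqrt n)$. Berman, Blum, Fiat, Karloff, Ros\'en and
Saks~\cite{BBFKRS} achieved $O(n^{4/9}\log n)$ with randomization. To our
knowledge it has remained open whether the randomized ratio is polynomial in
$n$.

We show that it is not. Our algorithm has competitive ratio
\[
  2^{O(\sqrt{\log n\log\log n})}
\]
in the plane, for both kinds of target. For the wall problem among boxes in
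$\R^d$ its ratio is $n^{1-1/(d-1)+o(1)}$, and we prove a lower bound of
$\Omega(n^{1-1/(d-1)})$. This determines the exponent of the randomized wall
problem in every dimension. In three dimensions, for example, the exponent
is $1/2$, whereas the deterministic exponent is $2/3$~\cite{BRS}.

The algorithm divides the space into corridors, divides these into narrower
corridors, and so on. At each level it has to find out which corridor
contains the shortest path. The difficulty is that it has no yardstick. The
shortest path may run straight for a long distance and then wind through a
dense cluster of obstacles, so slow progress is no evidence against a
corridor. We therefore measure each try against the traveller's own recent
progress, and call it a \emph{leap} if it gains more ground than the
preceding $\Theta(\log n)$ tries together. Leaps are rare among all tries,
whatever the obstacles are. But a try of the right corridor at a random
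moment is likely to be a leap, unless the traveller is already keeping pace
with the shortest path. Counting leaps thus separates the right corridor
from most of the others.

\subsection{Motivation}

Lane closures and construction are among the sources of hidden restrictions
named in~\cite{AL}. Think of a wide road on which any lane may be closed
over any stretch. A driver learns of a closure on reaching it, and pays for
each change of lane. This is essentially the wall problem with thin
rectangles, and the deterministic lower bound of~\cite{PY} uses obstacles of
just this kind. We return to this version in Sec.~\ref{sec:ext}. General
rectangles model a robot among buildings or on a warehouse floor.

The problem is also a basic example of an online problem in which
information has to be paid for. A driver who could see every closure in the
next stretch would face a metrical task system on a line, and such systems
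have polylogarithmic randomized ratios~\cite{BBBT}. The traveller sees only
what it touches, and looking at another lane costs as much as moving there.
Our result shows that on a road this handicap costs only a subpolynomial
factor. In three or more dimensions it costs a polynomial one.

\subsection{Preliminaries}
\label{sec:prelim}

The dimension $d\ge2$ is fixed, and constants may depend on it. We put
$D=d-1$ and write a point as $(x,y)$ with $x\in\R$ and $y\in\R^D$. Motion in
the direction of increasing $x$ is \emph{forward}, and motion that changes
only $y$ is \emph{sideways}. The line $y=p$ is \emph{lane $p$}. We use
$\|\cdot\|$ for the maximum norm on $\R^D$. Logarithms are to base $2$.

A \emph{scene} is a set of pairwise disjoint, open, bounded, axis-parallel
boxes with all sides of length at least $1$. Only finitely many of them meet
any bounded region. A point is \emph{free} if it is in no box. Every
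boundary point of a box is free, so, as in~\cite{BRS}, the traveller can
pass between boxes that touch. The traveller knows its position and the
target, moves through free points, and learns a box when it touches the box.
Our algorithm for the wall problem needs even less: it only feels its way
along faces.

In the wall problem the traveller starts at the origin, which is free, and
stops as soon as it reaches the hyperplane $x=n$, where $n\ge1$. Let
$\OPT\ge n$ be the length of a shortest free path to the target. A
randomized algorithm has \emph{competitive ratio} $\rho(n)$ if in every
scene the expected length of its path is at most $\rho(n)\cdot\OPT$. The
scene is fixed before the algorithm makes its random choices.

We use the greedy paths of~\cite{BRS}. Given two perpendicular axis
directions, a \emph{greedy path} moves in the first direction whenever it
can. When a box is in the way, it moves along that box in the second
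direction until the box ends. A greedy path is free, is monotone in both
directions, and never gets stuck.

Let $N=\lceil 2n\rceil$ and $\xi_j=\min(j/2,n)$ for $0\le j\le N$. The
\emph{column} of a traveller at $(x,y)$ is the largest $j$ with
$\xi_j\le x$. For the analysis, fix a shortest path to the wall, and for
$1\le j\le N$ let $(\xi_j,y_j)$ be its first point with $x=\xi_j$. The
points $(\xi_j,y_j)$ are free, and
\begin{equation}\label{eq:ref}
  \|y_j\|\le\OPT \ \text{ for all } j,
  \qquad
  \sum_{j=1}^{N-1}\|y_{j+1}-y_j\|\le\OPT .
\end{equation}
For integers $0\le c<e\le N$, the \emph{stretch} $(c,e]$ is the sequence
$y_{c+1},\dots,y_e$. Its \emph{variation} is the sum of the distances
between its consecutive terms.

\subsection{Related work}

The $\Omega(\sqrt n)$ lower bound for deterministic travellers is due to
Papadimitriou and Yannakakis~\cite{PY}. Blum, Raghavan and
Schieber~\cite{BRS} matched it with an algorithm that sweeps back and forth
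across a window, going around small obstacles and letting large ones drive
the sweep. They reach a point target by combining this with an algorithm for
the \emph{room problem}, in which the target is already enclosed by a known
path. Bar-Eli et al.~\cite{BBFY} later found the optimal deterministic ratio
for the room problem, which is $\Theta(\log n)$. We take from~\cite{BRS} the
greedy paths, the treatment of small obstacles, the doubling of the window,
and the passage from a wall to a point.

The closest earlier result is the $O(n^{4/9}\log n)$ bound of Berman et
al.~\cite{BBFKRS}, which answered the question of~\cite{BRS} whether
randomization helps at all. In the other direction, Karloff, Rabani and
Ravid~\cite{KRR} proved a randomized lower bound of $\Omega(\log\log n)$, so
no constant ratio is possible. Blum, Karloff, Rabani and Saks~\cite{BKRS}
proved a nearly logarithmic lower bound for a related server problem on
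equally spaced points of a line. Blum and Chalasani~\cite{BC} studied
repeated trips through the same scene.

On graphs, travel with hidden blocked edges is known as the Canadian
Traveller Problem~\cite{PY}. With $k$ blocked edges the deterministic ratio
is $2k+1$ and the randomized ratio is at least $k+1$~\cite{Westphal}; see
Demaine et al.~\cite{DHLS} for randomized algorithms. On unit-weight grids
the deterministic ratio is $\Theta(\sqrt k)$~\cite{BCMPS}. Our bounds do not
depend on the number of obstacles.

Two other areas supply ingredients for our algorithm, although their results
do not apply to our problem. Algorithms for metrical task systems recurse on
a hierarchy of subspaces~\cite{BKRS,BBBT}, as we do, but they see the cost
of every state. Bandit algorithms see only the option they choose. We borrow
from them the scheme of repeatedly halving a set of candidates~\cite{KKS},
and bandits with movement costs on a line have been studied too~\cite{KLM}.
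In those problems time advances by one step per round, and the rewards have
a known scale. Here the traveller's own choices determine how quickly it
gets through the input, and the scale of a good outcome is unknown and keeps
changing.

\section{Algorithm for reaching a wall}
\label{sec:alg}

We first describe the idea on a small example. Suppose that there are $b$
lanes and that one of them is interrupted only $b$ times. A \emph{try} of a
lane follows it to its next interruption. Trying the lanes in turn may take
$b^2$ tries, because the good lane is used only once per cycle. We want to
manage with little more than $b$ tries. Suppose that we try lanes at random,
and that we typically spend many tries between two interruptions of the good
lane. Then a try of the good lane usually skips over ground that would have
taken many further tries, and so it is a leap. Few lanes can leap this
often, and we discard the others.

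Random tries need long sideways moves, so we can afford this method only for
small $b$. We therefore apply it recursively, with corridors in place of
lanes. The recursion has depth $h\ge1$, to be chosen later. Put
\[
  b=\lceil n^{1/(Dh)}\rceil+1,\qquad
  A=(2b+1)^D,\qquad
  \lambda=\lceil\log(N+A+1)\rceil,
\]
\[
  K=16\lambda,\qquad M=32A\lambda^2 .
\]
Given a guess $W$ for $\OPT$, define for $0\le\ell\le h$
\[
  z_\ell=W b^{\ell-h},\qquad r_\ell=2b\,z_\ell .
\]
The procedure $\Cross(\ell,p)$ is meant to keep up with the shortest path
while that path stays within distance $r_\ell$ of lane $p$ and moves
sideways by at most $z_\ell$ in total. The algorithm calls $\Cross(h,0)$
once for each of the guesses $W=n,2n,4n,\dots$, without returning to the
start in between, and it halts the moment the traveller reaches the wall.

\begin{samepage}
\begin{tabbing}
\quad\=99\quad\=\quad\=\quad\=\kill
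\>$\Cross(\ell,p)$:\\
\>1\>\textbf{if} $\ell=0$ \textbf{then} run $\Probe(p)$ and return;\\
\>2\>let $S=\{\,p+r_{\ell-1}v : v\in\{-b,\dots,b\}^D\,\}$;\\
\>3\>\textbf{while} $S$ is not empty \textbf{do}\\
\>4\>\>\textbf{for} $t=1,\dots,M$ \textbf{do}\\
\>5\>\>\>choose $q\in S$ uniformly at random and run $\Cross(\ell-1,q)$;\\
\>6\>\>keep in $S$ only the lanes that made at least $M/(8|S|)$ leaps in
       these $M$ rounds;
\end{tabbing}
\end{samepage}

An execution of Line~5 is a \emph{round}, and an iteration of the
\textbf{while} loop is a \emph{phase}. It remains to explain Line~1
(Sec.~\ref{sec:probe}) and Line~6 (Sec.~\ref{sec:leap}).

\subsection{Probing a lane}
\label{sec:probe}

The procedure $\Probe(p)$ has two steps. In the first step the traveller
moves to lane $p$. It corrects the $D$ sideways coordinates one at a time,
each by a greedy path whose second direction is forward. If it starts in
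lane $p'$, it moves sideways by at most $D\|p-p'\|$.

In the second step it moves forward along lane $p$. When it is stopped by
the front face of a box, it searches that face in each of the $2D$ sideways
axis directions, up to distance $r_0$, for an edge. If it finds one, it goes
over that edge, forward along the side of the box, and along the rear face
back to lane $p$, and it continues forward. If it finds none, it returns to
lane $p$ and the probe ends.

The traveller never moves backward, so its column never decreases.

\subsection{Counting leaps}
\label{sec:leap}

Consider one phase of one call. Let $c_t$ be the traveller's column after
round $t$ of the phase. For $t\le0$ let $c_t$ be its column at the start of
the phase. Round $t$ is a \emph{leap} if
\begin{equation}\label{eq:leap}
  c_t-c_{t-1}>c_{t-1}-c_{t-1-K}.
\end{equation}
The leap is credited to the lane $q$ chosen in that round. Every call keeps
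its own counts, and they are reset in each phase. In Line~6, $|S|$ is the
size of $S$ during the phase.

\section{Correctness and analysis}

\subsection{Justifying the selection rule}

In this section we show that Line~6 empties $S$ quickly, but is unlikely to
discard a good lane before that lane has done its job. The first fact holds
for every scene and for all random choices.

\begin{lemma}\label{lem:few}
Every phase reduces $|S|$ by at least half. Hence a call $\Cross(\ell,p)$
with $\ell\ge1$ has at most $\lambda$ phases and at most $T=32A\lambda^3$
rounds.
\end{lemma}

\begin{proof}
Consider $K$ consecutive rounds $u+1,\dots,u+K$ of a phase. If one of them,
round $t$, is a leap, then $t-1-K<u$, and so
$c_t-c_{t-1}\ge c_{t-1}-c_u+1$. Therefore
\[
  1+c_t-c_u\ge2\,(1+c_{t-1}-c_u).
\]
The quantity $1+c_t-c_u$ starts at $1$, never decreases, and is at most
$N+1$. So at most $\lambda$ of these $K$ rounds are leaps. Since $K$ divides
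$M$, the phase has at most $\lambda M/K=M/16$ leaps. A lane needs $M/(8|S|)$
of them to survive, so at most $|S|/2$ lanes survive. Initially
$|S|=A<2^\lambda$, and thus $S$ is empty after at most $\lambda$ phases.
\end{proof}

Now consider a call that starts in column $e_0$. Fix columns
$e_0<e_1<\dots<e_m$, and call $e_1,\dots,e_m$ the \emph{checkpoints}. They
are used only in the analysis. If round $t$ of a phase starts before $e_m$,
its \emph{goal} is the first checkpoint $e_i>c_{t-1}$. We call the round
\emph{masked} if
\begin{equation}\label{eq:mask}
  e_i-c_{t-1}\le c_{t-1}-c_{t-1-K},
\end{equation}
and \emph{clear} otherwise. Whether a round is clear is determined before
its lane is chosen. By~\eqref{eq:leap}, a clear round in which the traveller
reaches or passes the goal is a leap.

\begin{lemma}\label{lem:mask}
A phase has at most $mK\lambda$ masked rounds.
\end{lemma}

\begin{proof}
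Let $t<t'$ be masked rounds with the same goal $e_i$ and with
$t\equiv t'\pmod K$. Then $t-1\le t'-1-K$, and~\eqref{eq:mask} for round
$t'$ gives
\[
  e_i-c_{t-1}\ \ge\ e_i-c_{t'-1-K}\ \ge\ 2\,(e_i-c_{t'-1}).
\]
So the distance to the goal at least halves from one such round to the next.
This distance is an integer between $1$ and $N<2^\lambda$. Hence there are
at most $\lambda$ masked rounds for each of the $m$ goals and each of the
$K$ residues.
\end{proof}

\begin{lemma}\label{lem:select}
Condition on everything that happens before a call $\Cross(\ell,p)$ with
$\ell\ge1$, and fix $m\le A$ checkpoints. Suppose that the initial set $S$
contains a lane $q^*$ with the following property: whenever $q^*$ is chosen
in a round that has a goal, then, whatever has happened so far, the
traveller reaches or passes the goal in that round with probability at least
$1/2$. Then the call reaches or passes $e_m$ with probability at least
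$3/4$.
\end{lemma}

\begin{proof}
Consider a phase that begins with $q^*\in S$, and condition on the history
up to its beginning. Let $a=|S|$. Call a clear round \emph{successful} if it
chooses $q^*$ and reaches or passes its goal. For $1\le j\le M/2$ let
$X_j=0$ if the phase has a $j$th clear round and that round is not
successful, and let $X_j=1$ otherwise. Given $X_1,\dots,X_{j-1}$, we have
$X_j=1$ with probability at least $1/(2a)$. So $X=\sum_j X_j$ stochastically
dominates a binomial variable with mean $\mu=M/(4a)\ge8\lambda^2$. By the
Chernoff bound,
\[
  \Pr[X<\mu/2]\le\exp(-\mu/8)\le\exp(-\lambda^2).
\]

Suppose that the phase ends before column $e_m$. Then all its $M$ rounds
have goals. By Lemma~\ref{lem:mask} at most $AK\lambda=M/2$ of them are
masked, so at least $M/2$ are clear. Every successful round is a leap, and
so $q^*$ is credited with at least $X$ leaps. It survives if
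$X\ge\mu/2=M/(8a)$. Thus the probability that the phase ends before $e_m$
and discards $q^*$ is at most $\exp(-\lambda^2)$.

If the call ends before $e_m$, then it ends with $S$ empty, so one of its
phases has discarded $q^*$. By Lemma~\ref{lem:few} this has probability at
most $\lambda\exp(-\lambda^2)$, which is less than $1/4$ because
$\lambda\ge2$.
\end{proof}

The lemma assumes nothing about the lanes other than $q^*$. It does need the
checkpoints to be fixed in advance, and this is where we use that the scene
does not depend on the random choices.

\subsection{Justifying the recursion}

We say that a stretch \emph{fits} $(\ell,p)$ if all its terms are within
distance $r_\ell$ of $p$ and its variation is at most $z_\ell$. If a stretch
fits $(\ell,p)$, then so does every stretch contained in it. We will show
that $\Cross(\ell,p)$ is likely to get past any stretch that fits, beginning
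with level $0$.

\begin{lemma}\label{lem:probe}
If $\Probe(p)$ ends in column $c<N$, then $\|y_{c+1}-p\|>r_0$.
\end{lemma}

\begin{proof}
The probe ends at a point $(x,p)$ on the front face of a box, where
$\xi_c\le x<\xi_{c+1}$. The box has length at least $1$ and
$\xi_{c+1}\le x+1/2$, so the hyperplane at $\xi_{c+1}$ passes through its
interior. Since no edge was found, the box extends more than $r_0$ from lane
$p$ in every sideways axis direction. It therefore contains every point
$(\xi_{c+1},y)$ with $\|y-p\|\le r_0$. But $(\xi_{c+1},y_{c+1})$ is free.
\end{proof}

\begin{lemma}\label{lem:cross}
Suppose that $\Cross(\ell,p)$ is called with the traveller in column $c$,
and that the stretch $(c,e]$ fits $(\ell,p)$. Then, whatever has happened
before, the call reaches or passes column $e$ with probability at least
$3/4$.
\end{lemma}

\begin{proof}
We use induction on $\ell$. For $\ell=0$, Lemma~\ref{lem:probe} shows that
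the probe cannot end in any of the columns $c,\dots,e-1$.

Let $\ell\ge1$. The initial set $S$ is a grid of spacing
$r_{\ell-1}=2z_\ell$ that extends to distance $b\,r_{\ell-1}=r_\ell$ from
$p$. So it contains a lane $q^*$ with $\|y_{c+1}-q^*\|\le z_\ell$. As the
stretch has variation at most $z_\ell$, \emph{all} its terms are within
distance $2z_\ell=r_{\ell-1}$ of $q^*$.

Cut $(c,e]$ from left to right into stretches
$(e_0,e_1],\dots,(e_{m-1},e_m]$, making each as long as possible subject to
having variation at most $z_{\ell-1}$. Each part except the last, together
with the step to the next term, has variation more than
$z_{\ell-1}=z_\ell/b$. Hence $m\le b\le A$. Every part fits $(\ell-1,q^*)$.

Take $e_1,\dots,e_m$ as the checkpoints. If a round starts in column $c'$
and has goal $e_i$, then $(c',e_i]$ is contained in $(e_{i-1},e_i]$, and so
it fits $(\ell-1,q^*)$. By induction, if the round chooses $q^*$ it reaches
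or passes its goal with probability at least $3/4$. Since $e_m=e$,
Lemma~\ref{lem:select} completes the proof.
\end{proof}

\subsection{Analyzing the distance travelled}

The total forward motion is $n$, so we need only bound the sideways motion.
Long sideways moves occur only between rounds at high levels of the
recursion, and there are few of those.

\begin{lemma}\label{lem:cost}
There is a constant $C$ such that the sideways distance travelled under the
guess $W$ is at most $b^2(C\lambda^3)^h\,n^{1-1/D}\,W$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:few} there are at most $T^{h-\ell}$ calls at level $\ell$,
and in particular at most $T^h$ probes.

Consider the first steps of the probes. All lanes probed during
$\Cross(\ell,p)$ are within distance $r_\ell+\dots+r_1\le2r_\ell$ of $p$. So
if the innermost call containing two consecutive probes has level $\ell$,
their lanes are at most $4r_\ell=4b^\ell r_0$ apart. There are at most
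$T^{h-\ell+1}$ such pairs. Since $T\ge2b$, these distances add up to at most
\[
  \sum_{\ell=1}^{h}T^{h-\ell+1}\cdot4b^\ell r_0
  \ =\ 4b\,T^h r_0\sum_{\ell=1}^{h}(b/T)^{\ell-1}
  \ \le\ 8b\,T^h r_0 .
\]
The very first probe starts from lane $0$ or from a lane probed under the
previous guess. It adds a distance of at most $4r_h\le4T^h r_0$.

In the second step of a probe the traveller moves sideways by $O(r_0)$ for
each box that stops it. Every such box except the last one in the probe is
passed, and this increases $x$ by at least $1$. So there are at most $T^h+n$
such encounters in all.

The sideways distance is thus $O((b\,T^h+n)\,r_0)$. From
$n^{1/(Dh)}\le b\le3n^{1/(Dh)}$ we get $A\le9^D n^{1/h}$, and hence
\begin{equation}\label{eq:params}
  T^h\le(32\cdot9^D\lambda^3)^h\,n,
  \qquad
  r_0=2Wb^{1-h}\le2Wb\,n^{-1/D}.
\end{equation}
The lemma follows.
\end{proof}

\begin{theorem}\label{thm:wall}
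For every fixed $d\ge2$ the wall problem in $\R^d$ has a randomized
algorithm with competitive ratio
\[
  n^{1-1/(d-1)}\cdot2^{O(\sqrt{\log n\log\log n})}.
\]
In the plane the ratio is $2^{O(\sqrt{\log n\log\log n})}$.
\end{theorem}

\begin{proof}
Let $W^*$ be the first guess that is at least $\OPT$. Since $\OPT\ge n$, we
have $W^*\le2\,\OPT$. By~\eqref{eq:ref}, every stretch fits $(h,0)$ under
any guess $W\ge W^*$. By Lemma~\ref{lem:cross}, each such guess brings the
traveller to the wall with probability at least $3/4$. So the guess $2^iW^*$
is used with probability at most $4^{-i}$, and the expected sum of all
guesses used is at most
\[
  W^*+\sum_{i\ge0}4^{-i}\,2^iW^*\le6\,\OPT .
\]
By Lemma~\ref{lem:cost} the competitive ratio is at most
$1+6b^2(C\lambda^3)^h n^{1-1/D}$. For $n<4$ take $h=1$, which gives a
constant. Otherwise take $h=\lceil\sqrt{\log n/\log\log n}\,\rceil$. Then
$\lambda=O(\log n)$, and both $\log b$ and $h\log(C\lambda^3)$ are
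$O(\sqrt{\log n\log\log n})$.
\end{proof}

\section{Extensions}
\label{sec:ext}

We add three results: (1) a lower bound showing that the exponent in
Theorem~\ref{thm:wall} is optimal; (2) an algorithm for a point target in
the plane; and (3) a version for a road with hidden forbidden edges.

The lower bound hides a straight tunnel in a wall of bricks. It is needed
only for $d\ge3$, since the exponent in the plane is $0$.

\begin{theorem}\label{thm:lower}
For every fixed $d\ge3$, every randomized algorithm for the wall problem in
$\R^d$ has competitive ratio $\Omega(n^{1-1/(d-1)})$.
\end{theorem}

\begin{proof}
Assume $n\ge d$, and let $u=n^{1-1/D}$ and $\eta=2du$. We first build a
scene $\Sigma$. For $i=1,\dots,\lfloor n\rfloor$ fill the layer $i-1<x<i$
with \emph{bricks} of length $1$. Their cross-sections are the cubes of side
$\eta$ cut out by the hyperplanes on which some sideways coordinate is
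congruent to $2ui$ modulo $\eta$. Only $d$ different tilings of $\R^D$
occur.

When a free path first reaches the middle of layer $i$, one of its sideways
coordinates is congruent to $2ui$. There are only $d-1$ such coordinates, so
among any $d$ consecutive layers two use the same one. Between those two
moments that coordinate changes by at least $2u$. Hence, with
$L=u\lfloor n/d\rfloor$, every free path to the wall in $\Sigma$ has length
at least $2L$.

Let $g=\lceil3(2dn)^{1/D}\rceil$ and
$P=\{u,\,u+\eta,\,\dots,\,u+(g-1)\eta\}^D$. For $p\in P$ obtain the scene
$\Sigma_p$ by cutting in two every brick that lane $p$ meets, along the
hyperplane on which the first sideways coordinate equals that of $p$. The
pieces have width at least $u\ge1$. The hyperplane $x=0$ and lane $p$ are
free in $\Sigma_p$, so its shortest path has length $O(n+g\eta)=O(n)$.

Fix the random choices of an algorithm and follow it in $\Sigma$ for
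distance $L$. Cut this path into at most $n$ pieces of length at most
$\eta$. The projection of a piece to $\R^D$ meets at most $3^D$ closed cubes
of each tiling, and each cube contains at most one point of $P$. So there
are at most $d\,3^Dn\le|P|/2$ points $p\in P$ for which the path touches a
brick that is cut in $\Sigma_p$. For all other $p$ the algorithm follows the
same path in $\Sigma_p$, and so travels at least $L$. Averaging over the
random choices, there is a $p$ for which the expected distance in $\Sigma_p$
is at least $L/2=\Omega(un)$.
\end{proof}

Bricks farther than $L$ from the origin play no part in this argument, so
the scenes may be taken to be finite.

Next we turn to a point target in the plane. Here we follow Blum, Raghavan
and Schieber~\cite{BRS}. The next lemma is a version of their recursive room
algorithm, and we prove it in the form that we need. Take a point $q$ as the
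origin. A \emph{staircase around $q$} with \emph{extents} $\alpha,\beta\ge0$
is a free axis-parallel path from $(\alpha,0)$ to $(0,\beta)$ that moves
only left and up. We use the same name for its mirror images in the other
quadrants. To \emph{visit} $q$ means to arrive at $q$ or, if $q$ is not
free, at the boundary of the rectangle that contains it.

\begin{lemma}\label{lem:room}
Let $k\ge2$ and $i\ge0$ be integers. A traveller standing on a known
staircase around $q$ with extents $\alpha<k^i$ and $\beta$ can visit $q$ by
travelling $O(k\,2^i(\alpha+\beta))$, without leaving the region
$B=[0,\alpha]\times[0,\beta]$.
\end{lemma}

\begin{proof}
We bound the distance by $F_i\cdot(\alpha+\beta)$, by induction on $i$. If
$i=0$, walk along the staircase to $(\alpha,0)$ and then left. Since
$\alpha<1$, any rectangle that is in the way contains $q$. So we can take
$F_0=2$.

For $i\ge1$ we repeatedly shrink the staircase. Let $\Gamma$ be the current
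staircase and $\alpha',\beta'$ its extents. If one of them is $0$, then $q$
is on $\Gamma$ and we walk there. Otherwise let
\[
  q'=\bigl(\max(\alpha'-\alpha/k,\,0),\ \max(\beta'-\beta/k,\,0)\bigr).
\]
We first move to a free point $v\in B$ with $v\le q'$ in both coordinates.
If $\Gamma$ has such a point, we walk to it. If not, part of $\Gamma$ is a
staircase around $q'$ with extents at most $\alpha/k$ and $\beta/k$, and we
visit $q'$ recursively. If $q'$ is free, take $v=q'$. Otherwise we are on
the boundary of the rectangle $R$ containing $q'$, and if $R$ contains $q$
we have finished. If it does not, then its left side has $x\ge0$ or its
bottom side has $y\ge0$, and that side contains a suitable $v$. The top
right corner of $R$ is in $B$, because both ends of the staircase around
$q'$ are free. So the part of the boundary of $R$ in $B$ is connected, and
we follow it to $v$.

From $v$ follow a greedy path down and left until it meets an axis. Suppose
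that this is the $x$-axis; the other case is symmetric. Then follow a greedy
path up and left until it meets $\Gamma$ or the $y$-axis. This last path,
continued along $\Gamma$ if necessary, is a new staircase around $q$. Its
first extent is at most $\max(\alpha'-\alpha/k,0)$, and its second is at
most $\beta'$.

After at most $2k$ repetitions one extent is $0$. Each repetition costs at
most $F_{i-1}(\alpha+\beta)/k+O(\alpha+\beta)$. Hence
$F_i\le2F_{i-1}+O(k)$, and so $F_i=O(k\,2^i)$.
\end{proof}

\begin{theorem}\label{thm:point}
In the plane, there is a randomized algorithm that reaches a free target
point at distance $n$ with competitive ratio
$2^{O(\sqrt{\log n\log\log n})}$.
\end{theorem}

\begin{proof}
Follow a greedy path toward the target until one coordinate agrees with that
of the target. This costs at most $2n$. Choose coordinates so that the
traveller is now at the origin and the target is $(n',0)$, with
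$0\le n'\le n$. If $n'<1$, no rectangle fits between these two free points,
and we walk straight to the target.

Otherwise use Theorem~\ref{thm:wall} to reach the line $x=n'$. Let $Z$ be
the distance this takes. There is a free path to that line of length at most
$2n+\OPT\le3\,\OPT$, so the expectation of $Z$ is at most
$2^{O(\sqrt{\log n\log\log n})}\cdot\OPT$. By symmetry assume that the
traveller arrives at $(n',-\gamma)$ with $0\le\gamma\le Z$.

From there follow a greedy path $\Gamma$ up and left until $y=0$ or $x=0$.
In the first case $\Gamma$ is a staircase around the target. In the second
case retrace all steps to the origin, and follow a greedy path down and
right until it meets $\Gamma$ or the line $x=n'$. This path, continued along
$\Gamma$ to $(n',-\gamma)$ if necessary, is a staircase around the target.
Either way we have spent $O(Z)$, and the extents are at most $n'$ and
$\gamma$. Now apply Lemma~\ref{lem:room} with
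$i=\lceil\sqrt{\log n}\,\rceil+1$ and $k=2^i$. Since $n'+\gamma\le2Z$, the
remaining distance is at most $2^{O(\sqrt{\log n})}Z$.
\end{proof}

Finally we return to graphs. A \emph{road} of length $n$ has vertices
$(j,y)$ for integers $0\le j\le n$ and $y$. It has unit-length edges in both
directions between $(j,y)$ and $(j,y+1)$, and a unit-length \emph{forward
edge} from $(j-1,y)$ to $(j,y)$. An arbitrary set of forward edges is
forbidden. The traveller starts at $(0,0)$, must reach a vertex with $j=n$,
and learns that an edge is forbidden only by trying it. We assume that a
permitted path exists.

\begin{theorem}\label{thm:road}
There is a randomized algorithm that traverses a road of length $n$ with
competitive ratio $2^{O(\sqrt{\log n\log\log n})}$, regardless of the number
of forbidden edges.
\end{theorem}

\begin{proof}
Use the algorithm of Sec.~\ref{sec:alg} with $D=1$ and $N=n$, taking $j$ as
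the column. Let $y_j$ be the lane in which a fixed shortest path enters
column $j$. Then~\eqref{eq:ref} holds. Redefine $\Probe(p)$ to try the
forward edges in all integer lanes within distance $r_0$ of $p$. It takes a
permitted one and repeats, and it ends when there is none.
Lemma~\ref{lem:probe} is then immediate, and so Lemma~\ref{lem:cross} holds
as before. Rounding to integer lanes adds $O(T^h+n)$ to the distance for
each guess. By~\eqref{eq:params} and $W\ge n$, this is within the bound of
Lemma~\ref{lem:cost}. The proof of Theorem~\ref{thm:wall} now applies.
\end{proof}

In the terms of~\cite{AL}, this algorithm discovers only $n^{o(1)}\cdot\OPT$
exceptions in expectation, since it finds at most one per vertex that it
visits.

\section{Conclusion}

We considered travel among obstacles that are found only by meeting them, in
the model where the traveller continues from the point of failure. Among
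axis-parallel rectangles in the plane, randomization lowers the competitive
ratio from $\Theta(\sqrt n)$ to $n^{o(1)}$. For the wall problem in
dimension $d$ the optimal ratio is $n^{1-1/(d-1)+o(1)}$. These results are
asymptotic, and we have made no attempt to reduce the constants.

In the plane a gap remains between our upper bound and the known lower
bounds. The natural question is whether the ratio is polylogarithmic. Our
recursion loses a factor $O(\log^3n)$ per level, and even a constant loss
per level would give only $2^{O(\sqrt{\log n})}$, so a further idea seems to
be needed. It would also be interesting to handle general convex obstacles,
among which the traveller cannot always change lanes without losing ground.

\end{document}
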